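\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\OO}{\mathscr{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Stable pairs and stable vector bundles on Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Calabi-Yau threefolds, stable pairs, stable bundles, moduli, Fourier-Mukai transforms.}
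\subjclass[2020]{Primary 14J60; Secondary 14F08, 14J32, 14N35}

\begin{abstract}
We prove that on every Calabi-Yau threefold there is a Fourier-Mukai autoequivalence taking all the Pandharipande-Thomas stable pairs of a given class to slope stable vector bundles. The same holds for PT-stable 2-term complexes of any coprime rank and degree. No fibration is needed: the main ingredient is the spherical twist by a line bundle on an isolated Noether-Lefschetz surface. As an application, each of these moduli spaces of complexes is isomorphic to a union of connected components of a moduli space of stable vector bundles on the same threefold.
\end{abstract}

\maketitle

\section{Introduction}

A Fourier-Mukai transform identifies two moduli problems, and it is most useful when one of them is better understood than the other. On K3 and abelian surfaces, for instance, Minamide-Yanagida-Yoshioka \cite{MYY} used such transforms to identify moduli of Bridgeland stable complexes with moduli of stable (twisted) sheaves.

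On a Calabi-Yau threefold, the best known stable complexes are the stable pairs of Pandharipande-Thomas \cite{PT} and their higher-rank analogues, the PT-stable objects of Bayer \cite{Bayer} and Lo \cite{Lo1,Lo2}. The problem of transforming such complexes into stable sheaves was taken up by Lo in \cite{Lo}. On an elliptic threefold, he used the transform of Bridgeland-Maciocia \cite{BM} to embed an open part of a moduli stack of complexes into a moduli stack of Gieseker stable sheaves. The complexes in this open part have reflexive cohomology in degree $-1$, so no stable pair with a nonempty curve is among them. Later results on stability under threefold transforms, such as \cite{LZ,MP,OS}, also use an elliptic fibration or the structure of an abelian variety.

On a threefold such as the quintic there is no fibration. The obvious autoequivalences are built from line bundles and the spherical twist by $\OO_X$. After a large twist, they replace a sheaf by its syzygy sheaf, whose stability has been studied by Ein-Lazarsfeld-Mustopa \cite{ELM}, by Rekuski \cite{Rek} in rank one, and by Mondal \cite{Mon} on surfaces. Applied to a complex, however, the same operation replaces each cohomology sheaf by its syzygy sheaf, and so it does not produce a sheaf. We know of no earlier result that turns the stable pairs of an arbitrary class into stable sheaves.

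\subsection{Overview of results}

We solve this problem on every Calabi-Yau threefold $X$. Our main result, Theorem \ref{main}, concerns the 2-term complexes $E$ for which $H^{-1}(E)$ is slope stable and torsion-free, $H^0(E)$ is 0-dimensional, and
\[
\Hom(\OO_y,E)=0 \quad\text{for all } y\in X.
\]
It says that, once the Chern character is fixed, a single autoequivalence of $D(X)$ takes all these complexes to slope stable vector bundles. The autoequivalence is composed of shifts, line bundles and four spherical twists.

In Theorem \ref{moduli} we deduce that the whole moduli space of PT-stable objects of coprime rank and degree is isomorphic to a union of connected components of a moduli space of stable vector bundles on $X$. This applies to every stable pair space $P_n(X,\beta)$. In particular, every Pandharipande-Thomas invariant is the virtual count of a compact moduli space of stable bundles, with no singular sheaves added (Corollary \ref{pairs}).

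\subsection{Notation}

We work over $\CC$. Throughout, $X$ is a Calabi-Yau threefold, i.e.\ a smooth projective threefold with $\omega_X\cong\OO_X$ and $H^1(\OO_X)=0$, and $D(X)$ is its bounded derived category. We fix an ample divisor $H$, which we may assume is very ample. We put $\deg G=c_1(G)H^2/H^3$ and $\mu=\deg/\rk$. For sheaves, `stable' and `semistable' refer to $\mu$. The \emph{rank} of a space of sections is the rank of the subsheaf it generates. Restrictions and tensor products of complexes are derived, and $\mathbb D$ is the derived dual.

An object $L$ is spherical if $\RHom(L,L)\cong\CC\oplus\CC[-3]$. It then defines a Fourier-Mukai autoequivalence $T_L$ \cite{ST}, with exact triangles
\[
\RHom(L,E)\otimes L\to E\to T_LE,\qquad T_L^{-1}E\to E\to \RHom(E,L)^\vee\otimes L .
\]

\subsection{A review of PT-stable objects}\label{review}

We consider the following property of $E\in D(X)$:
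\begin{itemize}
\item[(S)] $H^{-1}(E)$ is a stable torsion-free sheaf, $H^0(E)$ has finite length, the other cohomology sheaves vanish, and $\Hom(\OO_y,E)=0$ for all $y\in X$.
\end{itemize}
Complexes with property (S) and fixed Chern character $ch$ form a bounded family. Indeed, $ch_i(H^{-1}(E))$ is fixed for $i\leq2$ and bounded below for $i=3$, so Maruyama's theorem applies as in \cite[Proposition 3.4]{Lo1}.

Suppose $ch_0<0$ is coprime to $ch_1H^2$. Then (S), PT-stability and PT-semistability are equivalent \cite[Proposition 2.24]{Lo2}. These objects form a proper algebraic space $M^{PT}(ch)$ \cite[Theorem 1.1]{Lo2}, which is open in Inaba's space of simple complexes \cite{Inaba}. When $ch=(-1,0,\beta,n)$ and the determinant is trivial, they are exactly the stable pairs $[\OO_X\to F]$ \cite[Proposition 6.1.1]{Bayer}.

\section{From complexes to vector bundles}

The aim of this section is to prove Theorem \ref{main}.

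\subsection{Outline of strategy}

Let $E$ have property (S). After twisting $E$ by a large multiple of $H$, write $A=H^{-1}(E)$ and $Q=H^0(E)$.
\begin{itemize}
\item[Step 1.] Construct an autoequivalence $\Psi$ that takes points to stable bundles. Slopes of subsheaves of transforms can then be estimated by restricting cohomology classes to certain theta divisors in $X$.
\item[Step 2.] Find a spherical line bundle $L$ on a surface in $X$ such that $L\otimes\GG$ has only first cohomology, for all bundles $\GG$ in a given bounded family. Then $S=\Psi(L[1])$ is a vector bundle.
\item[Step 3.] Describe the subsheaves of nearly maximal slope in a direct sum of any number of copies of $S$.
\item[Step 4.] Show that $F=\Psi T_L^{-1}(E)$ is a vector bundle, with an exact sequence $0\to\Psi(A)\to V\otimes S\to F\to\Psi(Q)\to0$ for some vector space $V$. Deduce its stability from Step 3.
\end{itemize}
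Five large integers $w,k,m,b,t$ will appear. They are chosen in this order.

\subsection{A kernel with stable fibres}

The next lemma is due to Rekuski \cite{Rek} in rank one. We also need it in higher rank. Like his proof, ours counts sections of a globally generated quotient.

\begin{lemma}\label{syz}
Let $F$ range over a bounded family of stable torsion-free sheaves on $X$. For $k\gg0$, the kernel $M$ of $H^0(F(k))\otimes\OO_X\to F(k)$ is stable.
\end{lemma}

\begin{proof}
Put $h=H^3$, $r=\rk F$ and $\kappa=\rk M/\deg F(k)=hk^2/6+O(k)$. Given a torsion-free sheaf $G$, let $C$ be the intersection of two general members of $|H|$, and divide degrees on $C$ by $h$. Restricting twice gives
\begin{equation}\label{count1}
h^0(G)\leq\sum_{j\geq0}(j+1)\,h^0(G(-j)|_C).
\end{equation}
A semistable bundle on $C$ of rank $\rho$ and slope $\mu\geq0$ has $h^0\leq\rho(h\mu+1)$. Hence, if the Harder-Narasimhan (HN) slopes $\mu_1,\dots,\mu_{\rk G}$ of $G|_C$ are nonnegative, then
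\begin{equation}\label{count2}
h^0(G)-\rk G\leq\sum_i\mu_i\big(h\mu_i^2/6+c_0(\mu_i+1)\big),
\end{equation}
where $c_0$ depends only on $h$.

Suppose $M$ is not stable. Choose a saturated subsheaf $0\neq M'\subsetneq M$ of maximal slope, and let $G=(H^0(F(k))\otimes\OO_X)/M'$. This is a globally generated extension of $F(k)$ by $M/M'$. As $\mu_{\max}(M/M')\leq0$, we have $\mu_{\max}(G)\leq\mu(F(k))$. Since $\mu(M')\geq\mu(M)$, we also have
\begin{equation}\label{count3}
h^0(G)-\rk G\geq\rk M'\geq\kappa\deg G.
\end{equation}
Thus $\deg G<\deg F(k)$, and $\deg G>0$ by \eqref{count2}.

Let $G'$ be an HN factor of $G$. It lies in a globally generated sheaf of degree at most $\deg G$, so the subsheaves of $G'|_C$ have degree at most $O(k)$. In particular only boundedly many HN slopes of $G'|_C$, counted with multiplicity, exceed $k/4$. By the Grauert-M\"ulich theorem \cite[Theorem 3.1.2]{HL}, consecutive slopes differ by at most $1$. So if one of them is at least $k/2$, then $G'$ has bounded rank and all of them equal $\mu(G')+O(1)$.

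Let $G_1\subset G$ be formed by the HN factors of slope at least $k/2$, and let $G_2=G/G_1$. The slopes of $G_2|_C$ lie in $[0,k/2+O(1)]$, so \eqref{count2} gives $h^0(G_2)-\rk G_2\leq\frac{\kappa}{2}\deg G_2$. By \eqref{count3}, $G_1\neq0$ and $h^0(G_1)\geq\kappa\deg G_1$. The rank $r_1$ of $G_1$ is bounded, and the slopes $\mu_i$ of $G_1|_C$ lie between $k/2-O(1)$ and $k+O(1)$. Now \eqref{count2} gives $\sum\mu_i(k^2-\mu_i^2)\leq O(k^2)$, so $\mu_i=k+O(1)$ for all $i$.

Write $\deg G_1=r_1\mu(F(k))-\epsilon$, where $0\leq\epsilon=O(1)$. For $j\leq k-O(1)$ we have $h^0(G_1(-j)|_C)=\frac{r_1}{r}\chi(F(k-j)|_C)-h\epsilon$, and the remaining terms of \eqref{count1} contribute $O(k)$. Since $\rk M=\sum_{j=0}^k(j+1)\chi(F(k-j)|_C)+O(k)$, we obtain
\[
\tfrac{r_1}{r}\rk M-\epsilon\kappa=\kappa\deg G_1\leq h^0(G_1)\leq\tfrac{r_1}{r}\rk M-\epsilon hk^2/2+O(k).
\]
As $rh\epsilon$ is an integer, $\epsilon=0$. Then $G_1$ is semistable of slope $\mu(F(k))$, and it maps nontrivially to the stable sheaf $F(k)$. Hence $r_1\geq r$ and $\deg G\geq\deg G_1\geq\deg F(k)$, a contradiction.
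\end{proof}

For $0\ll k_1\ll k_2$, we now fix the autoequivalence
\[
\Psi=T_{\OO_X}\circ(-\otimes\OO_X(k_2))\circ T_{\OO_X}\circ(-\otimes\OO_X(k_1))\circ T_{\OO_X}[-3].
\]
The first twist takes $\OO_y$ to its ideal sheaf, up to shift. By two applications of Lemma \ref{syz}, $P_y:=\Psi(\OO_y)$ is a stable sheaf for every $y$. It is locally free, being a third syzygy. So the kernel $\mathcal P$ of $\Psi$ is a vector bundle on $X\times X$. We write $r$ for its rank and $P^x$ for its restriction to $X\times\{x\}$. The derived fibre of $\Psi(J)$ at $x$ is $R\Gamma(X,J\otimes P^x)$.

\subsection{Theta divisors}

We use the effective restriction theorem \cite[Theorem 5.2]{Langer}. It says that a stable sheaf remains stable on every smooth divisor in $|lH|$ on which it is torsion-free, once $l$ exceeds a bound depending only on its rank and discriminant.

Fix $0\ll l_1\ll l_2$, and let $C\subset X$ be a general complete intersection curve of type $(l_1,l_2)$. Then all the $P_y|_C$ are stable. They are pairwise non-isomorphic, since $H^1(P_y^\vee\otimes P_{y'}\otimes I_C)=0$ and $\Hom(P_y,P_{y'})=0$ for $y\neq y'$. Let $W$ be a stable bundle of rank $w$ on $C$ with $\chi(P_y\otimes W)=0$. As in Faltings' work \cite{Faltings}, we test slopes against $W$. For $G\in D(X)$, define the integer
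\[
\theta(G)=-\chi(C,G\otimes W)=wl_1l_2H^3\big(\mu(P_y)\rk G-\deg G\big).
\]
Thus a larger value of $\theta/\rk$ means a smaller slope.

Let $q:X\times C\to X$ be the projection. Then $Rq_*(\mathcal P\otimes W)$ is represented by a map between two bundles of the same rank. Let $f$ be its determinant and $\Theta$ the zero scheme of $f$. Let $\Lambda\subset H^0(\OO_\Theta(\Theta))$ consist of the derivatives $\partial f|_\Theta$ of $f$ as $W$ varies.

\begin{lemma}\label{theta}
If $w$ is sufficiently large and divisible and $W$ is general, then:
\begin{itemize}
\item[(a)] $\Theta$ is a smooth member of $|m_0H|$, where $m_0>0$ is proportional to $w$. It misses any given finite set and is transverse to any given smooth surface. We have $Rq_*(\mathcal P\otimes W)=N[-1]$ for a line bundle $N$ on $\Theta$.
\item[(b)] For $x\in C$, the map $\psi:P^x|_\Theta\to N\otimes W_x^\vee$ induced by the sequence $0\to W\to W(x)\to W_x\to0$ is the inclusion of a subbundle.
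\item[(c)] $\Lambda$ has no base points and separates the points of $\Theta$.
\end{itemize}
\end{lemma}

\begin{proof}
We work on $C$, with the usual slope. Put $W'=W^\vee\otimes\omega_C$, so that $H^1(P_y\otimes W)^\vee=\Hom(P_y,W')$ and $H^0(P_y\otimes W)=\Hom(W',P_y\otimes\omega_C)$.

Suppose a general $W'$ contains a member $P'$ of a $u$-dimensional family of bundles. By generic smoothness, we may assume that every first-order deformation of $W'$ contains a first-order deformation of $P'$ within the family. Since $\Ext^1(W',W')\to\Ext^1(P',W')$ is surjective, it follows that
\begin{equation}\label{extbound}
\dim\Ext^1(P',W')\leq u.
\end{equation}

Let $P'$ be the saturation of the image of a nonzero map $P_y^{\oplus2}\to W'$. Its HN slopes lie between $\mu(P_y)$ and $\mu(W')=\mu(P_y)+g(C)-1$, so it belongs to a bounded family independent of $w$. If $\mu(P')>\mu(P_y)$, then $-\chi(P',W')\geq w/r$, which \eqref{extbound} excludes for large $w$. So the image is saturated, and isomorphic to $P_y$ or $P_y^{\oplus2}$. In the second case $\dim\Ext^1(P',W')=\dim\Hom(P',W')\geq4>\dim X$, which is also excluded.

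Thus $\dim\Hom(P_y,W')\leq1$ for every $y$, and a nonzero map $\alpha:P_y\to W'$ is a subbundle inclusion. Dually, a nonzero map $\beta:W'\to P_y\otimes\omega_C$ is surjective. For fixed $y$, \eqref{extbound} with $u=0$ shows that a general $\Theta$ misses $y$. Hence $Rq_*(\mathcal P\otimes W)[1]$ is a line bundle on $\Theta$. The fibre of $\psi$ at $y$ is the fibre of $\alpha$ at $x$, which proves (b).

At $y\in\Theta$, the derivative of $f(y)$ along $\xi\in\Ext^1(W',W')$ is, up to a nonzero scalar, the Serre pairing of $\xi$ with $\alpha\beta:W'\to W'\otimes\omega_C$. The image of $\alpha\beta$ is $P_y\otimes\omega_C$, so this map is nonzero and determines $y$. This proves (c). It also shows that the universal theta divisor is smooth over $X$, so smoothness and transversality follow from generic smoothness.

Finally, $\Theta\neq\varnothing$ because the transposed kernel also defines an equivalence. For a curve $Z\subset X$ we have $\Theta\cdot Z=\theta(\Psi\OO_Z)$. Each factor of $\Psi$ acts linearly on Hilbert polynomials, and $\theta(P_y)=0$. So this number is a fixed multiple of $H\cdot Z$. As $\Pic X$ is discrete, $\OO_X(\Theta)$ depends only on the numerical class of $W$, and it does so additively. Taking $w$ divisible gives $\Theta\in|m_0H|$.
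\end{proof}

We call $(C,x,W)$ as in Lemma \ref{theta} \emph{test data}. For fixed $w$ they form a bounded family. \emph{General} test data are obtained by choosing first $C$, then $x$, then $W$ general with respect to the objects under discussion. By the projection formula,
\begin{equation}\label{proj}
H^i(C,\Psi(J[1])\otimes W)=H^i(\Theta,J\otimes N)\quad\text{for } J\in D(X).
\end{equation}
Suppose that $\Psi(J[1])$ is a sheaf, $K$ is a subsheaf, and $H^0(\Theta,J\otimes N)=0$ for general test data. Then the fibre $K_x$ is a subspace of $H^1(X,J\otimes P^x)$, and $H^0(C,K\otimes W)=0$. By naturality, the map induced by $\psi$ factors as
\begin{equation}\label{factor}
K_x\otimes W_x\to H^1(C,K\otimes W)\to H^1(\Theta,J\otimes N),\quad\text{where } h^1(C,K\otimes W)=\theta(K).
\end{equation}
So if $\theta(K)$ is small, then $K_x$ has a small restriction to $\Theta$.

To exploit this, we differentiate with respect to $\Theta$. This device is familiar from the study of general hyperplane sections of linear series \cite{Green}; compare also \cite[Lemma 2.3]{Mon}. Let $J\in D(X)$ satisfy
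\begin{equation}\label{depth}
\Hom(\OO_y,J[i])=0\quad\text{for all $y\in X$ and $i\leq1$},
\end{equation}
or equivalently $\mathbb DJ\in D^{\leq1}(X)$. Fix $C$, and assume that $J|_\Theta$ is a sheaf with no nonzero sections for general $W$. Put
\[
M_j=H^1(X,J(-j\Theta)),\qquad R_j=H^1(\Theta,J(-j\Theta)|_\Theta).
\]
For a subspace $U\subset M_0$ and $j\geq0$, let $U_j\subset R_j$ be the image of $\{u\in M_j: f^ju\in U\}$.

\begin{lemma}\label{deriv}
For general $W$, we have $\dim U=\sum_{j\geq0}\dim U_j$ and $\Lambda\cdot U_{j+1}\subset U_j$.
\end{lemma}

\begin{proof}
Since $\OO_\Theta(-\Theta)$ is a subbundle of $\Lambda^\vee\otimes\OO_\Theta$, the sheaf $J(-j\Theta)|_\Theta$ has no sections for $j\geq0$. So the sequence $0\to M_{j+1}\xrightarrow{f}M_j\to R_j$ is exact. By \eqref{depth} and Serre duality, $M_j=0$ for $j\gg0$. This gives the first claim.

The spaces $\{u: f^{j+1}u\in U\}$ form a vector bundle near a general $W$. Let $u$ be a local section of it. Differentiating $f^{j+1}u\in U$ gives $f^j\big((j+1)(\partial f)u+f\partial u\big)\in U$, which proves the second claim.
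\end{proof}

Let $\EE$ denote the following vector bundle on $\Theta$:
\[
\EE=N\oplus P^x|_\Theta\oplus\coker\psi\oplus\big(P^x\otimes\coker(\OO_\Theta(-\Theta)\to\Lambda^\vee\otimes\OO_\Theta)\big).
\]

\begin{coro}\label{positive}
Suppose $J$ satisfies \eqref{depth} and $\Psi(J[1])$ is a sheaf. Suppose also that, for general test data, $J|_\Theta$ is a sheaf and $H^0(\Theta,J\otimes\EE)=0$. Then $\theta(K)\geq1$ for every subsheaf $K\subset\Psi(J[1])$ of positive rank.
\end{coro}

\begin{proof}
By \eqref{factor}, $\theta(K)\geq0$. Suppose $\theta(K)=0$, and apply Lemma \ref{deriv} to $J\otimes P^x$ and $U=K_x$. By hypothesis, the maps $R_0\to H^1(J\otimes N)\otimes W_x^\vee$ and $R_{j+1}\to\Lambda^\vee\otimes R_j$ are injective. So $U_0=0$ by \eqref{factor}, and then $U_j=0$ for all $j$ by induction. Hence $\rk K=\dim U=0$.
\end{proof}

\subsection{Spherical sheaves on surfaces}

A line bundle can make the surface that carries it rigid. This is well known in the study of D4-branes \cite{DM}; see also \cite{FT}. The existence of such surfaces in every Calabi-Yau threefold follows from a theorem of Voisin.

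\begin{lemma}\label{flux}
For $m\gg0$, every dense Zariski open subset of $|mH|$ contains a smooth surface $D$ with a divisor class $\gamma$ such that $\gamma\cdot H=0$, $\gamma^2<0$, and
\[
L=\OO_D(t\gamma-bH)
\]
is spherical in $D(X)$ for all integers $b$ and $t\neq0$.
\end{lemma}

\begin{proof}
For $\lambda\in H^{1,1}(D)$, let $\mu_\lambda:H^0(\OO_D(D))\to H^2(\OO_D)$ be contraction with the Kodaira-Spencer class. By \cite[Proposition 2]{Voisin}, for $m\gg0$ and general $D$ there is a $\lambda$ for which $\mu_\lambda$ is surjective. It is then bijective, as $\omega_D=\OO_D(D)$.

We may take $\lambda$ real. By Green's criterion (see the proof of \cite[Proposition 1]{Voisin}), the map sending real $(1,1)$-classes on nearby surfaces to $H^2(D,\mathbb R)$ is a submersion at $\lambda$. After a small change of $(D,\lambda)$, we may therefore assume that $\lambda$ is rational. Subtracting a multiple of $H$ does not change $\mu_\lambda$. Clearing denominators, we obtain $\gamma$ with $\gamma\cdot H=0$ and $\mu_\gamma$ bijective. The Hodge index theorem gives $\gamma^2<0$.

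A first-order deformation of the sheaf $L$ on $X$ is a line bundle on a first-order deformation of $D$. The obstruction to extending $L$ is the injective map $t\mu_\gamma$, and $H^1(\OO_D)=0$. So $\Ext^1_X(L,L)=0$, and $L$ is spherical by Serre duality.
\end{proof}

Fix $w$, $D$ and $\gamma$. For general test data, $\Gamma=\Theta\cap D$ is a smooth connected curve. Put $d=\Theta\cdot\Gamma$. The degree of $L|_\Gamma$ is $-bH\cdot\Gamma$, which \emph{does not depend on $t$}. We always take $b$ large with respect to the finitely many bounded families of bundles on the curves $\Gamma$ that occur below. These bundles then have no sections after tensoring with $L$, and are globally generated after tensoring with $L^\vee$.

We then let $t\to\infty$. From now on $O(\cdot)$ and $o(\cdot)$ refer to this limit, and they are uniform in the test data and in the given bounded families. Put $\nu=-\gamma^2t^2/2$. For $\GG$ in a bounded family of torsion-free sheaves on $D$ and $t\gg0$, we have
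\begin{equation}\label{onlyH1}
H^0(\GG\otimes L)=H^2(\GG\otimes L)=0,\qquad h^1(\GG\otimes L)=\nu\rk\GG+O(t).
\end{equation}
Indeed, embed $\GG$ in a sum of copies of a fixed $\OO_D(i)$. A section of $\GG\otimes L$ gives an effective divisor of class $t\gamma+(i-b)H$, whereas effective divisors of fixed degree have only finitely many numerical classes. The rest follows from Serre duality and Riemann-Roch.

Let $\GG$ be a direct sum of any number of copies of a bundle from a bounded family on $D$. We apply Lemma \ref{deriv} to $J=\GG\otimes L$ and a subspace $U\subset H^1(\GG\otimes L)$. Write
\[
Y_j=U_j^\perp\subset R_j^\vee=H^0(\Gamma,\GG^\vee\otimes L^\vee(j\Theta)\otimes\omega_\Gamma),\qquad y_j=\dim Y_j,
\]
so that $\Lambda\cdot Y_j\subset Y_{j+1}$.

\begin{lemma}\label{growth}
For general $W$, the following hold.
\begin{itemize}
\item[(a)] The image of $U$ in $H^1(\GG\otimes L|_{i\Gamma})$ has codimension $\sum_{j<i}y_j$.
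\item[(b)] If $Y_j$ has rank $\rho$, then $y_{i+1}-y_i\geq\rho d$ for all $i\geq j+d$.
\item[(c)] If $Y_j$ has rank $\rk\GG$, then $\dim U\leq O(t)\cdot\max_{i\leq j+d}\dim U_i$. The implied constant does not depend on the number of copies.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The space $H^1(\GG\otimes L|_{i\Gamma})$ has a filtration with quotients $R_j$, $j<i$. The induced filtration on the image of $U$ has quotients $U_j$.

(b) Choose general $f_0,f_1,f_2\in\Lambda$. By Lemma \ref{theta}(c), the function $z=f_1/f_0$ has degree $d$ on $\Gamma$, and $f_2/f_0$ generates $\CC(\Gamma)$ over $\CC(z)$. Dividing by $f_0^i$, we view all the $Y_i$ inside one $\CC(\Gamma)$-vector space. For $i\geq j+d$, the $\CC(z)$-span of $Y=Y_i$ has dimension at least $\rho d$. Hence $Y^{(l)}=Y+zY+\dots+z^lY$ has dimension at least $(l+1)\rho d$. Multiplication by $z$ maps $Y^{(l)}/Y^{(l-1)}$ onto $Y^{(l+1)}/Y^{(l)}$, so all these quotients have dimension at least $\rho d$. Now use $Y^{(1)}\subset Y_{i+1}$.

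(c) We have $\dim R_{i+1}-\dim R_i=d\rk\GG$. So by (b), $\dim U_i$ is non-increasing for $i\geq j+d$. Moreover $M_i=0$ once $i$ exceeds a fixed multiple of $t$. This follows from Serre duality and Kodaira vanishing, applied to a resolution of $\GG^\vee$ by sums of powers of $\OO_D(-1)$.
\end{proof}

\begin{lemma}\label{rankbound}
Fix $j_0$, and let $\GG$ range over a bounded family of bundles on $D$. Let $U\subset H^1(\GG\otimes L)$ and $j\leq j_0$. If $Y_j$ has rank $\rho$ for general $W$, then
\[
\dim U\leq(\rk\GG-\rho)\nu+O(t).
\]
\end{lemma}

\begin{proof}
Choose filtrations of the bundles $\GG$ whose quotients are torsion-free of rank one and form a bounded family. Let $\mathcal L_i$ be the double duals of the quotients. They agree with the quotients near a general $\Gamma$. The graded pieces of $U$ map onto subspaces $U^i\subset H^1(\mathcal L_i\otimes L)$, and $\dim U\leq\sum\dim U^i+O(1)$.

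Fix a large integer $j_1$. Let $\rho'$ be the number of indices $i$ for which $U^i$ does not surject onto $H^1(\mathcal L_i\otimes L|_{j_1\Gamma})$. For these, $\dim U^i=O(t)$ by Lemma \ref{growth}(a) and (c). For the others, $\dim U^i\leq\nu+O(t)$. So it suffices to show that $\rho'\geq\rho$.

By Lemma \ref{growth}(a) and (b), the sum $\sum_{l<j_1}y_l$ is at most $\rho'dj_1^2/2$ and at least $\rho dj_1^2/2$. Both estimates hold up to terms linear in $j_1$, with coefficients independent of $t$ and $U$. Hence $\rho'\geq\rho$ if $j_1$ was chosen large enough.
\end{proof}

\subsection{Subsheaves of nearly maximal slope}

By \eqref{onlyH1}, $S=\Psi(L[1])$ is a vector bundle of rank $n=r\nu+O(t)$, with fibres $H^1(P^x\otimes L)$. Put $B=(L\otimes N)^\vee\otimes\omega_\Gamma$. By \eqref{proj}, $H^1(C,S\otimes W)=H^0(\Gamma,B)^\vee$. So
\[
c:=\theta(S)=h^0(\Gamma,B)
\]
is independent of $t$ and tends to infinity with $b$. We measure slopes relative to $S$ by the additive function
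\[
\delta(G)=\theta(G)-\frac{c}{n}\rk G.
\]

\begin{lemma}\label{dichotomy}
Let $0\neq K\subset S$. Then $\theta(K)\geq1$, and either $\theta(K)\geq c$ or $\rk K=O(t)$.
\end{lemma}

\begin{proof}
The first claim is Corollary \ref{positive} with $J=L$. Suppose $\theta(K)<c$, and take $U=K_x$. By \eqref{factor}, some nonzero $\eta\in H^0(B)$ annihilates the image of $U\otimes W_x$. Then $Y_0$ contains $\psi^\vee(\eta\otimes W_x)$, which has rank $r$ by Lemma \ref{theta}(b). Now apply Lemma \ref{growth}(c).
\end{proof}

The next proposition is the key to stability. It is essential that its bounds do not depend on $\dim V$.

\begin{pro}\label{structure}
Let $e\leq m$ be a positive integer, and take $b\gg0$ and then $t\gg0$. Let $V$ be any finite-dimensional vector space, and let $K\subset V\otimes S$ be a subsheaf with $\delta(K)\leq e+\frac12$. Then there is a subspace $V'\subset V$ such that the image of $K$ in $(V/V')\otimes S$ has rank $O(t)$, and $K\cap(V'\otimes S)$ has corank less than $n/2$ in $V'\otimes S$.
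\end{pro}

\begin{proof}
We may assume $c\geq4r(e+1)$. There are five steps.

\medskip\noindent\emph{Step 1.} Choose a basis of $V$. The corresponding flag induces a filtration of $K$, with graded pieces $K_i\subset S$. Call $i$ \emph{large} if $\theta(K_i)\geq c$. Let $p$ be the number of large indices, and put $s=\dim V-p$.

A large piece has $\delta\geq0$. By Lemma \ref{dichotomy}, any other nonzero piece has rank $O(t)$ and $\delta\geq\frac12$. So there are at most $2e+1$ of the latter, and $\rk K\leq pn+O(t)$. From the bound on $\delta(K)$ and the integrality of $\theta$, we get
\begin{equation}\label{numerics}
\theta(K)\leq pc+e,\qquad \rk K\geq\big(p-\tfrac1{4r}\big)n,\qquad \rk K_i\geq\big(1-\tfrac1{4r}\big)n\ \text{ for large } i.
\end{equation}

\medskip\noindent\emph{Step 2.} Take general test data and $U=K_x$. In this proof $M_j$ and $R_j$ refer to a single copy of $P^x\otimes L$, so $U\subset V\otimes M_0$ and $Y_j\subset V^\vee\otimes R_j^\vee$. We claim that $Y_0$ has rank at most $rs$.

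Fix an integer $j_1$ that is large in terms of $d,w,e$. By \eqref{numerics}, Lemma \ref{rankbound} and Lemma \ref{growth}(a), the fibre of each large piece surjects onto $H^1(P^x\otimes L|_{j_1\Gamma})$. Therefore
\begin{equation}\label{upper}
\sum_{j<j_1}(y_j-s\dim R_j)\leq0.
\end{equation}

Let $Z\subset V^\vee\otimes H^0(B)$ be the annihilator of the image of $H^1(C,K\otimes W)$. It does not depend on $x$. We have $\dim Z\geq sc-e$ by \eqref{numerics}, and $\psi^\vee(Z\otimes W_x)\subset Y_0$ by \eqref{factor}. The first nonzero coordinate of an element of $Z$ annihilates the image of the corresponding piece, so its index is not large. Thus, on forgetting the large coordinates, $Z$ maps isomorphically onto a subspace of $H^0(B)^{\oplus s}$ of codimension at most $e$.

Let $\Lambda_0\subset\Lambda$ be a pencil with no base points on $\Gamma$. As $b$ is large, the maps $H^0(B)\otimes W_x\to R_0^\vee$ and $R_j^\vee\otimes\Lambda_0\to R_{j+1}^\vee$ are surjective. Since $Y_j$ contains the image of $Z\otimes W_x\otimes\mathrm{Sym}^j\Lambda_0$, we obtain
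\begin{equation}\label{lower}
y_j-s\dim R_j\geq-(j+1)we\quad\text{for all } j\geq0.
\end{equation}
Suppose $Y_0$ had rank greater than $rs$. By Lemma \ref{growth}(b), $y_j-s\dim R_j$ would increase by at least $d$ at each step from $j=d$ on. Together with \eqref{lower} for $j\leq d$, this contradicts \eqref{upper}.

\medskip\noindent\emph{Step 3.} Let $\HH\subset V^\vee\otimes\OO_\Gamma$ be the subbundle such that $Z$ generically generates $\HH\otimes B$. By Lemma \ref{theta}(b), the space $\psi^\vee(Z\otimes W_x)$ has rank $r\rk\HH$. So $\rk\HH\leq s$ by Step 2. We claim that $\HH$ is trivial of rank $s$.

Suppose $\HH$ is not trivial. As $\HH^\vee$ is globally generated, $\det\HH^\vee$ is nontrivial and base point free, and there is an exact sequence
\[
0\to\det\HH\to\HH\to\OO_\Gamma^{\oplus(\rk\HH-1)}\to0.
\]
Since $\omega_\Gamma=\OO_\Gamma(m+m_0)$, a divisor of degree at most $m$ imposes independent conditions on the canonical series, and hence does not move. So $\det\HH^\vee$ has degree greater than $e$. As $b$ is large, any divisor of degree $e+1$ imposes independent conditions on $H^0(B)$. It follows that $\dim Z\leq h^0(\HH\otimes B)\leq sc-e-1$, a contradiction.

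Thus $\HH$ is trivial, and $c\rk\HH\geq sc-e$ forces $\rk\HH=s$. Write $\HH=(V/V')^\vee\otimes\OO_\Gamma$, where $\dim V'=p$. By Step 2, $Y_0\subset(V/V')^\vee\otimes R_0^\vee$. Dually, and using \eqref{lower},
\begin{equation}\label{Sigma}
V'\otimes R_0\subset U_0,\qquad \Sigma:=U_0/(V'\otimes R_0)\text{ has dimension at most } we.
\end{equation}

\medskip\noindent\emph{Step 4.} The subspace $V'$ is a rational function of $(C,W)$. We show that it does not depend on $W$. Fix $C$ and $x$, and let $v$ be a local holomorphic section of $V'$ near a general $W$. For fixed $z\in M_0$, \eqref{Sigma} lets us write
\[
v\otimes z=u+fz',\qquad u\in U,\quad z'\in V\otimes M_1,
\]
with $u$ and $z'$ holomorphic in $W$. Differentiate in two directions $\partial_1,\partial_2$, restrict to $\Gamma$, and reduce modulo $V'$. Denoting the result by a bar, we get $\overline{\partial_iv}\otimes\bar z-(\partial_if)\bar z'\in\Sigma$. Eliminating $\bar z'$ gives
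\[
\big(\partial_2f\cdot\overline{\partial_1v}-\partial_1f\cdot\overline{\partial_2v}\big)\otimes\bar z\ \in\ (\partial_1f)\Sigma+(\partial_2f)\Sigma\ \subset\ (V/V')\otimes R_{-1}.
\]
By \eqref{onlyH1}, $\bar z$ is an arbitrary element of $R_0$. A nonzero section of $\OO_\Gamma(\Theta)$ maps $R_0$ onto $R_{-1}$, and $\dim R_{-1}>2we$ as $b$ is large. So the expression in brackets vanishes. For general directions, $\partial_1f$ and $\partial_2f$ are linearly independent on $\Gamma$. Hence $\overline{\partial_iv}=0$, as required.

\medskip\noindent\emph{Step 5.} Now $V'$ depends only on $C$. Let $\bar U$ be the image of $K_x$ in $(V/V')\otimes M_0$. The space $Y_0$ attached to $\bar U$ is the same as that attached to $U$, and it has full rank $rs$. The proof of \eqref{lower} applies to $\bar U$ as well. Hence $\dim\bar U=O(t)$ by Lemma \ref{growth}(c).

At most one $p$-dimensional subspace $V'$ has this property for a given $K_x$. Indeed, two of them would give $\dim K_x\leq(p-1)n+O(t)$, contrary to \eqref{numerics}. So $V'$ is also a rational function of $x\in X$ alone. It is constant along a general curve $C$, and therefore constant. This proves the first assertion. The second follows from the first and \eqref{numerics}.
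\end{proof}

\subsection{The transform of a complex}

\begin{theorem}\label{main}
Let $X$ be a Calabi-Yau threefold with an ample divisor $H$, and let $ch$ be a Chern character. There are an integer $k$ and a spherical sheaf $L$ such that the autoequivalence
\[
\Phi=\Psi\circ T_L^{-1}\circ(-\otimes\OO_X(k))
\]
takes every complex $E$ with property (S) and $ch(E)=ch$ to a $\mu_H$-stable vector bundle.
\end{theorem}

\begin{proof}
Write $A=H^{-1}(E)$, $Q=H^0(E)$, $I=E[-1]$ and $a=\rk A$. Let $\ell$ bound the lengths of the sheaves $Q$. By (S), $I$ satisfies \eqref{depth}. All choices below are uniform in $E$, by boundedness.

\medskip\noindent\emph{Step 1: the parameters.} Choose $w$ as in Lemma \ref{theta}, and so large that every $A^{\vee\vee}|_\Theta$ is stable. A general $\Theta$ misses the support of $Q$ and the finitely many closed points where $A$ has depth one. It also contains no curve along which $A$ is singular. Then $I|_\Theta=A|_\Theta$ is torsion-free and stable, and we only use such $\Theta$.

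Replace $E$ by $E(k)$ for $k\gg0$. Then $A\otimes P^x$ and $A\otimes N$ have no higher cohomology. So $\Psi(A)$ is a vector bundle, and
\[
e:=\theta(\Psi A)=h^0(\Theta,A\otimes N)>0
\]
is the same for all $E$. By the Le Potier-Simpson criterion \cite[Theorem 4.4.1]{HL}, we may also assume that
\begin{equation}\label{LPS}
h^0(A')<\frac{e}{a}\rk A'\quad\text{for all } A'\subset A|_\Theta\otimes N\text{ with }0<\rk A'<a.
\end{equation}

Next choose $m\geq e$ so large that Lemma \ref{flux} applies and the spaces
\begin{equation}\label{vanish}
H^0(X,A^{\vee\vee}\otimes P^x(-m)),\quad H^0(\Theta,A\otimes\EE(-m)),\quad H^0\big(\Theta,({\textstyle\bigwedge^i}(A\otimes N))^{\vee\vee}(-m)\big)
\end{equation}
vanish, for $1\leq i\leq a$. The curves along which the sheaves $A$ are singular form a bounded family, and each imposes at least $m+1$ conditions on $|mH|$. So for large $m$ we can choose $(D,\gamma)$ such that $D$ contains none of them. Finally take $b\gg0$, with $c>e\ell r$, and then $t\gg0$.

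\medskip\noindent\emph{Step 2: the transform is a vector bundle.} The complex $\mathbb DI$ has cohomology in degrees $0$ and $1$, and $H^0(\mathbb DI)=A^\vee$. So $\mathbb DI|_D$ also lies in degrees $0$ and $1$, and it is a vector bundle outside a finite set. Since $\Hom_D(\OO_y,\mathbb DI|_D)=\Hom_D(I|_D,\OO_y[-2])=0$, the sheaf $\GG'=H^0(\mathbb DI|_D)$ is torsion-free. By \eqref{onlyH1}, the complex $\RHom(I,L)=R\Gamma(D,\mathbb DI\otimes L)$ is concentrated in degree $1$. Put
\[
V^\vee=\Ext^1(I,L).
\]
This space contains $H^1(\GG'\otimes L)$ with codimension $O(1)$, so $\dim V=a\nu+O(t)$.

The complex $\tilde I=T_L^{-1}I$ is the universal extension $V\otimes L\to\tilde I\to I$. Note that $\Hom(\tilde I,L)=0$. Put $F=\Psi(\tilde I[1])$. Its cohomology lies in degrees $-1$ and $0$, and there is an exact sequence
\begin{equation}\label{four}
0\to H^{-1}(F)\to\Psi(A)\to V\otimes S\to H^0(F)\to\Psi(Q)\to0.
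\end{equation}

We claim that $\Psi(A)\to V\otimes S$ is injective on every fibre. Let $0\neq\alpha\in H^0(A\otimes P^x)$. By \eqref{vanish}, $\alpha$ induces a nonzero map $\GG'\to P^x|_D$. Its kernel, image and cokernel lie in bounded families, and the cokernel has $O(t)$ sections after tensoring with $L$. By \eqref{onlyH1}, the map $H^1(\GG'\otimes L)\to H^1(P^x\otimes L)$ has rank at least $\nu-O(t)>0$. So some element of $V^\vee$ does not kill $\alpha$, which proves the claim. As $\Psi(Q)$ is an iterated extension of bundles $P_y$, it follows that $F$ is a vector bundle. We have
\[
\theta(F)=c\dim V-e>0,\qquad\delta(F)=-e+o(1)<0.
\]

\medskip\noindent\emph{Step 3: the shape of a destabilising quotient.} Suppose $F$ is not stable. Then it has a semistable torsion-free quotient $G$ with $\mu(G)\leq\mu(F)$ and $\lambda:=\rk G/\rk F\in(0,1)$. Thus
\begin{equation}\label{destab}
\theta(G)>0,\qquad\delta(G)\geq\lambda\,\delta(F).
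\end{equation}
Let $K$ and $G_1$ be the kernel and cokernel of $V\otimes S\to G$. Then $K$ contains $\Psi(A)$. The sheaf $G_1$ is a quotient of $\Psi(Q)$, which is semistable with $\theta=0$, so $\delta(G_1)\leq\theta(G_1)\leq0$. By \eqref{destab},
\begin{equation}\label{ineq1}
\delta(K)-\delta(G_1)\leq\lambda(e+o(1)).
\end{equation}
So Proposition \ref{structure} applies to $K$, and gives a subspace $V'\subset V$.

For $v\in V'$, the map $v\otimes S\to G$ has kernel of rank greater than $n/2$. By Lemma \ref{dichotomy} the kernel has $\theta\geq c$, so the image has $\theta\leq0$. But every nonzero subsheaf of $G$ has $\theta>0$. Hence $V'\otimes S\subset K$.

Put $\bar V=V/V'$, $s=\dim\bar V$ and $\bar K=K/(V'\otimes S)\subset\bar V\otimes S$. Then $\bar K$ has rank $O(t)$, so $\rk G=sn+O(t)$. Now \eqref{ineq1} becomes
\begin{equation}\label{ineq2}
\theta(\bar K)-\theta(G_1)\leq\frac{es}{a\nu}+o(1).
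\end{equation}

\medskip\noindent\emph{Step 4: using the stability of $A$.} Let $\GG=\GG'^{\vee\vee}$, so that $\GG|_\Gamma=A^\vee|_\Gamma$ for general $\Gamma$. Let $U\subset H^1(\GG\otimes L)$ be the image of $\bar V^\vee\cap H^1(\GG'\otimes L)$. It has dimension $s-O(1)$. For general test data, let $\rho$ be the rank of the corresponding space $Y_0\subset H^0(\Gamma,A\otimes L^\vee\otimes\omega_\Gamma)$. By Lemma \ref{rankbound}, $s\leq(a-\rho)\nu+O(t)$.

Apply $H^1(C,-\otimes W)$ to $\Psi(A)\to\bar V\otimes S$. By \eqref{proj}, we obtain the map
\[
H^0(\Theta,A\otimes N)\to\bar V\otimes H^1(\Gamma,L\otimes N)
\]
given by multiplication with the classes in $\bar V^\vee$. Let $Z'$ be its kernel. The map factors through $H^1(C,\bar K\otimes W)$, so $\theta(\bar K)\geq e-\dim Z'$. Combining this with \eqref{ineq2} gives
\begin{equation}\label{ineq3}
e-\dim Z'\leq\theta(\bar K)\leq\theta(\bar K)-\theta(G_1)\leq e-\frac{e\rho}{a}+o(1).
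\end{equation}

We have $Z'|_\Gamma\cdot H^0(B)\subset Y_0$, so $Z'|_\Gamma$ has rank at most $\rho$. By the last vanishing in \eqref{vanish}, so does $Z'$. If $0<\rho<a$, then \eqref{LPS} gives $\dim Z'\leq(e\rho-1)/a$, contradicting \eqref{ineq3}. It remains to exclude $\rho=a$ and $\rho=0$.

\medskip\noindent\emph{Step 5: the case $\rho=a$.} Here \eqref{ineq3} gives $\theta(\bar K)=\theta(G_1)=0$, so $\bar K=0$ by Lemma \ref{dichotomy}. Then $\Psi(A)\to\bar V\otimes S$ vanishes, and hence so does $A\to I\to\bar V\otimes L[1]$. Therefore $\bar V^\vee$ lies in the image of $\Ext^2(Q,L)$. As $\dim\Ext^2(\OO_y,L)\leq1$ for every $y$, we get $s\leq\ell$, and so $\lambda\leq(\ell+o(1))/\dim V$. Multiplying \eqref{ineq1} by $n$, we find
\[
c\rk G_1\leq e\ell r/a+o(1)<c.
\]
Thus $G_1$ has rank and degree zero, so $G^{\vee\vee}=\bar V\otimes S$. This gives a nonzero element of $\Hom(F,S)=\Hom(\tilde I,L)=0$, a contradiction.

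\medskip\noindent\emph{Step 6: the case $\rho=0$.} Here $Z'=0$, and \eqref{ineq3} gives $\theta(\bar K)=e$ and $\theta(G_1)=0$. Hence $\theta(G)=sc-e$. Let $\bar V\otimes L\to\bar I\to I$ be the extension induced by $V\to\bar V$, and put $\bar F=\Psi(\bar I[1])$. We check that Corollary \ref{positive} applies to $\bar I$.

Condition \eqref{depth} holds because it holds for $L$ and $I$. The restriction $\bar I|_\Theta$ is a sheaf, namely an extension of $A|_\Theta$ by $\bar V\otimes L|_\Gamma$. Let $\alpha$ be a nonzero section of $A\otimes\EE$ on $\Theta$. By \eqref{vanish}, $\alpha|_\Gamma\neq0$. As $\EE^\vee\otimes L^\vee\otimes\omega_\Gamma$ is globally generated, $\alpha$ induces a nonzero map
\[
H^1(\Gamma,\GG\otimes L)\to H^1(\Gamma,\EE\otimes L).
\]
Since $Y_0=0$, the space $U$ surjects onto the source of this map. So $\alpha$ does not lift to $\bar I|_\Theta\otimes\EE$, and therefore $H^0(\Theta,\bar I\otimes\EE)=0$. In particular, for general $x$, an element of the kernel of $H^0(A\otimes P^x)\to\bar V\otimes S_x$ vanishes on a general $\Theta$, and so is zero. Thus $\Psi(A)\to\bar V\otimes S$ is injective, and $\bar F$ is the sheaf $F/(V'\otimes S)$.

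Now $G$ is a quotient of $\bar F$, and $\theta(\bar F)=sc-e=\theta(G)$. By Corollary \ref{positive}, the kernel of $\bar F\to G$ has rank zero. Hence $\delta(G)=\delta(\bar F)=\delta(F)$. As $\delta(F)<0$ and $\lambda<1$, this contradicts \eqref{destab}. So $F$ is stable.
\end{proof}

\section{Application: moduli of stable complexes}

We write $M^{lf}(ch')$ for the moduli space of $\mu_H$-stable vector bundles on $X$ with Chern character $ch'$. It is a quasi-projective scheme.

\begin{theorem}\label{moduli}
Let $X$ be a Calabi-Yau threefold with an ample divisor $H$, and suppose $ch_0<0$ is coprime to $ch_1H^2$. Then the autoequivalence $\Phi$ of Theorem \ref{main} induces an open and closed immersion
\[
M^{PT}(ch)\hookrightarrow M^{lf}(\Phi(ch)).
\]
That is, $M^{PT}(ch)$ is isomorphic, with its scheme structure, to a union of connected components of a moduli space of stable vector bundles on $X$.
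\end{theorem}

\begin{proof}
Both spaces are open in the algebraic space of simple complexes with no negative self-extensions \cite{Inaba}. A Fourier-Mukai equivalence commutes with base change and preserves $\Ext$ groups, so $\Phi$ induces an automorphism of this space. By Section \ref{review} and Theorem \ref{main}, it maps $M^{PT}(ch)$ into $M^{lf}(\Phi(ch))$, necessarily by an open immersion. The image is closed, since the source is proper and the target is separated.
\end{proof}

In particular $M^{PT}(ch)$ is projective. This consequence was proved by Pavel-Tajakka \cite{PaT}, for all threefolds, by a different method.

\begin{coro}\label{pairs}
For every Calabi-Yau threefold $X$, every polarisation, and all $\beta$ and $n$, the stable pair space $P_n(X,\beta)$ is isomorphic, via an autoequivalence of $D(X)$, to a union $M$ of projective connected components of a moduli space of stable vector bundles on $X$. The Pandharipande-Thomas invariant $P_{n,\beta}$ is the degree of the virtual class of $M$ constructed in \cite{Thomas}.
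\end{coro}

\begin{proof}
Since $\Pic X$ is discrete, $P_n(X,\beta)$ is open and closed in $M^{PT}(-1,0,\beta,n)$, so Theorem \ref{moduli} applies. Both virtual classes come from symmetric obstruction theories. By \cite{Behrend}, their degrees depend only on the underlying scheme.
\end{proof}

By the Uhlenbeck-Yau theorem \cite{UY}, the points of $P_n(X,\beta)$ thus correspond to irreducible Hermitian-Yang-Mills connections on $X$.

\begin{remark}
Suppose the Calabi-Yau threefold $X$ is elliptic, and fix a Chern character. The complexes $E$ of \cite[Theorem 3.1]{Lo} admit no nonzero maps from points, and $H^{-1}(E)$ is stable on the generic fibre. By \cite[Lemma 2.1]{BM}, they have property (S) for a suitable polarisation. So Theorem \ref{main} applies to them too, and takes them to locally free sheaves.
\end{remark}

\begin{remark}
The autoequivalence $\Phi$ depends on $ch$, and we give no bound on the rank of the resulting bundles. The space $M^{lf}(\Phi(ch))$ may have further components. Our argument does not cover complexes whose $H^{-1}$ is strictly semistable, or stable objects for a general Bridgeland stability condition. We do not know whether the latter can always be transformed into stable vector bundles.
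\end{remark}

\end{document}
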